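# Hilbert's irreducibility theorem with $S$-unit parameters

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $F(T,U,Y)$ be a polynomial over a number field, and let the parameter $U$ range over a finitely generated subgroup $\Gamma$ of a torus. For each single $\gamma\in\Gamma$, Hilbert's theorem gives many integers $t$ at which $F(T,\gamma,Y)$ keeps its Galois group. Corvaja and Zannier have asked, for the polynomial $Y^2-T-aU_1-bU_2$, whether there are integers $t$ which serve for all $\gamma$ together. We prove that there are, for every polynomial whose geometric Galois group does not degenerate on the torus, and somewhat more generally. The exceptional $t$ omit whole arithmetic progressions, and their number in an arbitrary interval is bounded with a power saving.

## Introduction

Let $k$ be a number field, let $T=(T_1,\ldots,T_n)$ and $U=(U_1,\ldots,U_r)$, and let $F\in k[T,U^{\pm1},Y]$ be monic in $Y$, with discriminant $D(T,U)\ne0$. We write $G$ for the Galois group of $F$ over $k(T,U)$, and $G_0$ for its Galois group over $\bar k(T,U)$. Let $\Gamma$ be a finitely generated subgroup of $(k^*)^r$. We call $t\in\mathbf Z^n$ *exceptional* if, for at least one $\gamma\in\Gamma$, either $D(t,\gamma)=0$ or the Galois group of $F(t,\gamma,Y)$ over $k$ is smaller than $G$. The set of exceptional points will be denoted by $E$.

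A single $\gamma$ such that $F(T,\gamma,Y)$ is separable with group $G$ contributes a thin set to $E$. Such a set omits a residue class [Sch1], and it has $O(N^{n-1/2}\log N)$ points in a cube of side $N$ (see [C], [Se]). For infinite $\Gamma$, however, $E$ is an infinite union of thin sets, and these results do not even show that $E\ne\mathbf Z^n$. The difficulty is that $\gamma$ may be enormous compared with $t$.

Corvaja and Zannier [CZ, Thm. 1.1] deduce from the Mordell–Lang theorem that a rational function omits infinitely many integer values on a finitely generated subgroup of a semiabelian variety. In [CZ, Ex. 1.3] they observe that the problem is open once a free rational variable is added. Their test case is to find many integers $t$ for which

$$y^2=t+a2^m+b3^{m'}\tag{1}$$

has no solution. They suggest that congruences may help with (1), but they see no approach when $2^m,3^{m'}$ are replaced by general $S$-units, except through the work of Bresciani [Br], which assumes conjectures of Lang.

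We shall answer this question for any number of $S$-units, and with the squares replaced by any thin set. Call a point $u\in(\bar k^*)^r$ *degenerate* if $D(T,u)=0$ identically, or if the Galois group of $F(T,u,Y)$ over $\bar k(T)$ is smaller than $G_0$.

**Theorem.** *Assume that the degenerate points lie in a finite union of translates of algebraic subgroups of $\mathbf G_m^r$, none of which meets $\Gamma$. Then there exist $c,\delta>0$ with the following properties.*

(i) *For all large $x$, the set $E$ meets at most $M^n\exp(-cx/\log x)$ residue classes modulo $M=\prod_{\sqrt x<p\le x}p$.*

(ii) *Every cube of side $N\ge1$ contains $O(N^{n-\delta})$ points of $E$, the implied constant depending only on $k,F,\Gamma$.*

*If $k=\mathbf Q$, $G=G_0$ and there are no degenerate points, one may take $\delta=0.35$.*

For large $x$ the modulus $M$ is coprime to any given integer. Hence, by (i), every residue class contains a smaller residue class disjoint from $E$.

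**Corollary.** (a) *Let $\Theta\subset k^n$ be a thin set, and let $\psi:\mathbf G_m^r\to\mathbf A^n$ be given by Laurent polynomials over $k$. Then $\mathbf Z^n\cap(\Theta+\psi(\Gamma))$ satisfies* (i) *and* (ii).

(b) *Let $a_1,\ldots,a_r\in\mathbf Q$ and let $S$ be a finite set of primes. Consider the integers $t$ such that $t+a_1u_1+\cdots+a_ru_r$ is a rational square for some $S$-units $u_1,\ldots,u_r$. An interval of length $N$ contains $O(N^{0.65})$ of them, and every arithmetic progression contains a progression with none of them.*

The closest earlier results concern purely exponential equations $t=a_1u_1+\cdots+a_ru_r$. Ádám, Hajdu and Luca [AHL], and then Bertók and Hajdu [BeH], study them modulo integers whose multiplicative group has a very small exponent. In [BeH] this gives Skolem's local-global principle for almost all $t$. We use moduli of the same kind. In their setting a class of exponents leaves a single residue for $t$, whereas in ours each prime removes only a fixed proportion of the residues.

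Proofs of forms of Vojta's height inequality have been announced very recently (see the account in [V, App. A]). We have not checked them and do not use them. Such an inequality should bound the height of $\gamma$ in terms of that of $t$, and so improve (ii) for cubes centred at the origin. A height bound does not by itself give the residue classes in (i), or an estimate independent of the position of the cube.

*Remark 1.* Some hypothesis is needed: if $\Gamma$ contains a degenerate point, then after a finite extension of $k$ every $t$ is exceptional. When the degenerate points are finite in number, the theorem assumes only that none of them lies in $\Gamma$. We shall see that they form a constructible set. Hence for $r=1$ and infinite $\Gamma$, the conclusion holds over every finite extension of $k$ *if and only if* $\Gamma$ contains no degenerate point. For example, for almost all $t$ none of the numbers $(2^m-3)t+1$ is a square. Likewise, given $d\ge2$ and $S$, for almost all $t$ the trinomial $Y^d+uY+t$ has symmetric Galois group for every $S$-unit $u$.

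*Remark 2.* We do not treat an arbitrary degenerate locus disjoint from $\Gamma$. For $F=Y^2-f(U)T-1$ this locus is the hypersurface $f=0$. A congruence obstruction for even one $t$ gives a modulus for which $f(\gamma)\equiv0$ has no solution in $\Gamma$. A treatment of the general case by congruences would thus contain Skolem's conjecture on exponential equations. Also, the exponent $0.35$ falls short of the value $1/2$ known for thin sets. The loss comes only from what we use about primes $p$ with smooth $p-1$; see (6) below.

*Remark 3.* For squares, both the number of units and the set $S$ may grow. Let $N$ be large, and let $s\ge1$ satisfy $s(|S|+1)\le\log N/(\log\log N)^3$. Then an interval of length $N$ contains at most $N\exp(-\log N/(\log\log N)^2)$ integers which are the sum of a rational square and at most $s$ $S$-units. This is proved at the end of the paper. Binary expansions show that, for $S=\{2\}$, the range of $s$ is best possible up to the power of $\log\log N$.

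*Proof of theorem.* The argument has three parts. By the Lang–Weil estimate, a prime $p$ at which $\gamma$ does not degenerate forbids a fixed proportion of the values of $t$ modulo $p$. Kummer theory and Chebotarev's theorem supply a positive density of such primes, simultaneously for all $\gamma$ in a coset of finite index. Among these primes we keep those for which $p-1$ divides a fixed integer $L$. Modulo all of them the coordinates of $\gamma$ become $L^{\rm th}$ roots of unity, so only $L^{O(1)}$ values of $\gamma$ have to be considered. Since the number of primes can be made much larger than $\log L$, we can afford to sieve separately for each value.

We first fix a model. Let $\mathcal O$ be a ring of $S$-integers of $k$ which contains the coefficients of $F$ and satisfies $\Gamma\subset(\mathcal O^*)^r$. Put

$$V=\operatorname{Spec}\mathcal O[T,U^{\pm1},D^{-1}].$$

The orderings of the roots of $F$ form a finite étale cover of $V$. Let $X$ be one of its connected components. Since $V$ is regular and integral, so is $X$, and $X\to V$ is an étale Galois cover with group $G$. Given a point of $V$ with values in a field, the residue field of any point of the fibre of $X$ is a splitting field of the specialized polynomial.

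We may enlarge $k$ as follows. Let $k_1$ be the algebraic closure of $k$ in the function field of $X$. It is Galois over $k$, of degree $[G:G_0]$. Let $k'\supset k_1$ be a number field; then $F$ has group $G_0$ over $k'(T,U)$. Suppose that $D(t,\gamma)\neq0$ and that $F(t,\gamma,Y)$ has group $G_0$ over $k'$, and let $K$ be its splitting field over $k$. The elements of $k_1$ are regular functions on the normal variety $X_k$, so $K\supset k_1$. Therefore

$$[K:k]\ge[Kk':k']\,[k_1:k]=|G|.$$

Thus a point which is exceptional over $k$ remains so over $k'$.

From now on we assume that $G=G_0$. We also assume, after enlarging $k$ and $\mathcal O$, that the translates in the hypothesis are given by equations

$$\phi_j(u)=c_j,\qquad j=1,\ldots,s,\tag{2}$$

where $\phi_j:\mathbf G_m^r\to\mathbf G_m^r$ is a homomorphism and $c_j\in(\mathcal O^*)^r$. By hypothesis, $c_j\notin\phi_j(\Gamma)$.

For a point $u$ of $\mathbf G^r_{m,\mathcal O}$, let $X_u\to V_u$ denote the fibre of our cover above $u$. Here $V_u$ is an open subset of affine $n$-space. A point $u\in(\bar k^*)^r$ is nondegenerate precisely when $X_u$ is nonempty and irreducible.

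By [EGA, 9.7.7], the points of $\mathbf G^r_{m,\mathcal O}$ at which $X_u$ is nonempty and geometrically irreducible form a constructible set. Take the complement of this set, and remove from it the closed subschemes (2). What is left is constructible and contains no closed point of the generic fibre, so it does not meet the generic fibre at all. By Chevalley's theorem its image in $\operatorname{Spec}\mathcal O$ is finite. Enlarging $\mathcal O$ once more, we obtain the following property.

(∗) *If $\mathfrak p$ is a maximal ideal of $\mathcal O$, and $u\in((\mathcal O/\mathfrak p)^*)^r$ satisfies none of the equations* (2), *then $X_u$ is nonempty and geometrically irreducible.*

We now classify the ways in which a pair $(t,\gamma)\in\mathbf Z^n\times\Gamma$ can be bad. We say that it has *type $0$* if $D(t,\gamma)=0$. For a proper subgroup $H$ of $G$, we say that it has *type $H$* if $D(t,\gamma)\ne0$ and $X/H$ has a $k$-rational point above $(t,\gamma)$. Every exceptional $t$ belongs to a pair of one of these types. Indeed, if the Galois group drops at $(t,\gamma)$, we take for $H$ the stabilizer of a closed point of the fibre of $X$.

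Let $\mathfrak p$ be a prime of $\mathcal O$ with residue field $\mathbf F_p$, and let $u\in(\mathbf F_p^*)^r$. Put $\Omega_0(\mathfrak p,u)=V_u(\mathbf F_p)$. For $H$ as above, let $\Omega_H(\mathfrak p,u)$ be the set of points of $V_u(\mathbf F_p)$ above which $X_u/H$ has no $\mathbf F_p$-point. Denoting reduction modulo $\mathfrak p$ by a bar, we have, for every type $\tau$,

$$(t,\gamma)\text{ has type }\tau\quad\Longrightarrow\quad\bar t\notin\Omega_\tau(\mathfrak p,\bar\gamma).\tag{3}$$

This is clear if $\mathfrak p$ divides $D(t,\gamma)$. Otherwise $\tau=H$, and $(t,\gamma)$ is a $\mathfrak p$-integral point of $V$. Since $X/H\to V$ is finite, a $k$-point above it is also $\mathfrak p$-integral, and may be reduced.

The next count is the usual one for thin sets (compare [Se, §3.6]); what we need is its uniformity in $u$. Put $\eta=1/(2|G|)$.

**Lemma 1.** *There is a number $p_0$ with the following property. If $p>p_0$ and $u\in(\mathbf F_p^*)^r$ satisfies none of the equations* (2) *modulo $\mathfrak p$, then $|\Omega_\tau(\mathfrak p,u)|\ge\eta p^n$ for every type $\tau$.*

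*Proof.* By (∗), the varieties $X_u$, $X_u/H$ and $V_u$ are geometrically irreducible of dimension $n$. They are fibres of finitely many fixed morphisms between schemes of finite type over $\mathbf Z$. By the Lang–Weil theorem in the uniform version of [P, Thm. 7.7.1], each has $p^n+O(p^{n-1/2})$ points over $\mathbf F_p$, with a constant independent of $\mathfrak p$ and $u$. This settles type $0$.

For $t\in V_u(\mathbf F_p)$, let $\nu(t)$ be the number of $\mathbf F_p$-points of $X_u/H$ above $t$. Then

$$\sum_t(\nu(t)-1)=O(p^{n-1/2}).$$

Exactly $|X_u(\mathbf F_p)|/|G|$ points $t$ lift to $X_u(\mathbf F_p)$, and for each of them $\nu(t)=[G:H]\ge2$. The negative terms of the sum are all equal to $-1$, and they correspond to the points of $\Omega_H(\mathfrak p,u)$. Hence this set has at least $p^n/|G|-O(p^{n-1/2})$ elements. ∎

We must now find primes modulo which $\gamma$ avoids (2). We do so by prescribing roots of unity as the values of power residue symbols, a technique used in [Sch2] and [Z].

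**Lemma 2.** *The group $\Gamma$ is a union of finitely many subsets $\Lambda$, each with the following property. There is a set $\mathcal P$ of prime numbers, of positive lower density among the primes, and for each $p\in\mathcal P$ a prime $\mathfrak p$ of $\mathcal O$ with residue field $\mathbf F_p$, such that no element of $\Lambda$ satisfies any of the equations* (2) *modulo $\mathfrak p$.*

*Proof.* Write $\mathcal O^*=\mu\times\langle\xi_1,\ldots,\xi_l\rangle$, where $\mu$ is finite of order $e$ and the $\xi_i$ are multiplicatively independent. The profinite completion of $\mathcal O^*$ is $\mu\times\widehat{\mathbf Z}^l$, and we write its elements as $\omega\xi^a$. The completion $\widehat\Gamma$ is compact. So it is enough to show that for each $g\in\widehat\Gamma$ there is an $m\ge 1$ such that $\Lambda=\Gamma\cap g\widehat\Gamma^m$ has the required property.

Every subgroup of a finitely generated abelian group is closed in the profinite topology. Since $c_j\notin\phi_j(\Gamma)$, it follows that $\phi_j(g)\ne c_j$. For each $j$ we may therefore choose a coordinate $w_j(U)$ of $\phi_j(U)c_j^{-1}$ such that

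$$w_j(g)=\omega_j\xi^{a_j}\ne1,\qquad\omega_j\in\mu,\quad a_j\in\widehat{\mathbf Z}^l.$$

If $e\mid m$ and $\gamma\in\Gamma\cap g\widehat\Gamma^m$, then

$$w_j(\gamma)=\omega_j\xi^{a},\qquad a\in\mathbf Z^l,\quad a\equiv a_j\pmod m.\tag{4}$$

We have to arrange that none of these numbers is $\equiv1\pmod{\mathfrak p}$.

Let $J$ be the set of those $j$ with $a_j\ne0$. Since $\widehat{\mathbf Z}$ is torsion-free, for $j\in J$ the vectors $b\in\mathbf Z^l$ with $a_j\cdot b=0$ form a subgroup of rank $<l$. Fix $b$ outside all these subgroups.

We recall a standard fact of Kummer theory (see [PS]). There is an integer $B\ge1$ such that, for every $q\ge 1$, the Galois group of

$$K_q=k(\zeta_q,\xi_1^{1/q},\ldots,\xi_l^{1/q})$$

over $k(\zeta_q)$ has index dividing $B$ in $(\mathbf Z/q\mathbf Z)^l$. Here $\zeta_q$ is a primitive $q^{\rm th}$ root of unity. Choose $q$ so that $eB\,a_j\cdot b\not\equiv0\pmod q$ for all $j\in J$. There is then an automorphism $\sigma$ of $K_q$ over $k(\zeta_q)$ which multiplies each $\xi_i^{1/q}$ by $\zeta_q^{Bb_i}$.

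Consider the primes $\mathfrak p\nmid eq$ of $\mathcal O$, of degree one, which lie below a prime $\mathfrak P$ of $K_q$ with Frobenius $\sigma$. By Chebotarev's theorem their residue characteristics form a set $\mathcal P'$ of positive lower density. For these primes we have $p\equiv1\pmod q$ and $\xi_i^{(p-1)/q}\equiv\zeta_q^{Bb_i}\pmod{\mathfrak P}$. If $eq\mid m$ and $j\in J$, then (4) gives

$$w_j(\gamma)^{e(p-1)/q}\equiv\zeta_q^{\,eB\,a_j\cdot b}\not\equiv1\pmod{\mathfrak P}.$$

In particular $w_j(\gamma)\not\equiv1\pmod{\mathfrak p}$.

It remains to deal with $j\notin J$, for which $\omega_j\ne1$. The density of the primes $p$ such that $\ell^h\mid p-1$ for some prime $\ell\mid e$ tends to $0$ as $h\to\infty$. Fix $h\ge1$ so large that removing these primes from $\mathcal P'$ leaves a set $\mathcal P$ of positive lower density, and put $m=qe^h$. For $j\notin J$, the factor $\xi^a$ in (4) is an $m^{\rm th}$ power. So for $p\in\mathcal P$ its order modulo $\mathfrak p$ is coprime to $e$. The order of $\omega_j$ modulo $\mathfrak p$ divides $e$, and it exceeds $1$ because $p\nmid e$. Again $w_j(\gamma)\not\equiv1\pmod{\mathfrak p}$. ∎

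The following lemma uses an argument of Erdős [E].

**Lemma 3.** *Let $\mathcal P$ be a set of primes of positive lower density. There exists $\theta<1$ such that, for large $x$, there are $\gg x/\log x$ primes $p\in\mathcal P$ with $\sqrt x<p\le x$ for which $p-1$ has no prime factor exceeding $x^\theta$.*

*Proof.* Let $1/2\le\theta<1$. If $p\le x$ and $p-1$ has a prime factor $\ell>x^\theta$, then $p=a\ell+1$ with $a<x^{1-\theta}$. For a given $a$, the upper bound sieve [HR, Thm. 3.12] shows that the number of primes $\ell\le x/a$ with $a\ell+1$ prime is $\ll x/(\varphi(a)\log^2x)$, with an absolute constant. Since $\sum_{a\le A}1/\varphi(a)\ll1+\log A$, the number of such $p$ is

$$\ll\Big(1-\theta+\frac1{\log x}\Big)\frac{x}{\log x},$$

again with an absolute constant. For $\theta$ close to $1$ and $x$ large, this is less than half the number of elements of $\mathcal P$ in $(\sqrt x,x]$. ∎

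Choose one $\theta$ which works for all the sets $\mathcal P$ of Lemma 2. For each of them, let $\mathcal Q=\mathcal Q(x)$ be the set of primes counted in Lemma 3.

*Claim.* For large $x$, the set $E$ is the union of at most $\exp(O(x^\theta\log x))$ sets $E'$ with the following property: for one of the sets $\mathcal Q$, and for every $p\in\mathcal Q$, the set $E'$ omits at least $\eta p^n$ residue classes modulo $p$.

To see this, put

$$L=\prod_{\ell\le x^\theta}\ell^{\lfloor\log x/\log\ell\rfloor},$$

the product being over primes. Then $\log L\le x^\theta\log x$, and $p-1$ divides $L$ for every $p$ in any of the sets $\mathcal Q$. Hence two elements of $\Gamma$ in the same coset of $\Gamma^L$ have the same reduction modulo each of the corresponding primes $\mathfrak p$. If $\Gamma$ has $\rho$ generators, there are at most $L^\rho$ such cosets.

Take a set $\Lambda$ of Lemma 2, a coset of $\Gamma^L$ which meets $\Lambda$, and a type $\tau$. Let $E'$ be the set of those $t$ such that $(t,\gamma)$ has type $\tau$ for some $\gamma$ lying both in $\Lambda$ and in the coset. These $O(L^\rho)$ sets have union $E$. Let $p$ belong to the set $\mathcal Q$ attached to $\Lambda$. All the relevant $\gamma$ have the same reduction $u$ modulo $\mathfrak p$, and by Lemma 2 this $u$ satisfies none of the equations (2). By (3), $E'$ omits $\Omega_\tau(\mathfrak p,u)$. Since $p>\sqrt x>p_0$, Lemma 1 proves the Claim.

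We can now prove (i). By the Chinese remainder theorem, each $E'$ meets at most $(1-\eta)^{|\mathcal Q|}M^n$ classes modulo $M$. We have $|\mathcal Q|\gg x/\log x$, while $x^\theta\log x=o(x/\log x)$. Summing over the sets $E'$ gives (i).

For (ii) we use the large sieve in the form of [Se, Thm. 10.1.1]. If a subset of $\mathbf Z^n$ lies in a cube of side $N$ and omits at least $\omega_pp^n$ classes modulo each prime $p$, where $0\le\omega_p<1$, then it has $O_n(N^n/W)$ elements, where

$$W=\sum_{\substack{q\le\sqrt N\\ q\ \text{squarefree}}}\ \prod_{p\mid q}\frac{\omega_p}{1-\omega_p}.$$

We may assume that $N$ is large. Fix $v$ with $1<v<1/\theta$, and put

$$x=(\log N)^v,\qquad\kappa=\Big\lfloor\frac{\log N}{2\log x}\Big\rfloor.$$

Apply the sieve to the part of $E'$ in our cube, with $\omega_p=\eta$ for $p\in\mathcal Q$ and $\omega_p=0$ otherwise. A product of $\kappa$ distinct primes of $\mathcal Q$ is at most $\sqrt N$. Moreover $|\mathcal Q|=x^{1-o(1)}$, $\kappa\le x^{1/v}$ and $x^\kappa=N^{1/2-o(1)}$. Therefore

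$$W\ge\binom{|\mathcal Q|}{\kappa}\eta^\kappa\ge\Big(\frac{\eta|\mathcal Q|}{\kappa}\Big)^{\kappa}\ge N^{\frac12(1-\frac1v)-o(1)}.\tag{5}$$

Since $v\theta<1$, the number of sets $E'$ is $N^{o(1)}$. As $v$ may be taken arbitrarily close to $1/\theta$, we conclude from (5) that (ii) holds for every

$$\delta<\frac{1-\theta}{2}.\tag{6}$$

Finally, suppose that $k=\mathbf Q$, that $G=G_0$ and that there are no degenerate points. Then $k$ need not be enlarged, and we may take $\Lambda=\Gamma$ and let $\mathcal P$ consist of all large primes. The proof of (ii) used Lemma 3 only through the estimate $|\mathcal Q|=x^{1-o(1)}$. Baker and Harman [BaH, Thm. 1] have shown that, for some constant $C$ and all large $x$, there are at least $x/(\log x)^C$ primes $p\le x$ such that $p-1$ has no prime factor exceeding $x^{0.2961}$. So we may take $\theta=0.2961$ in (6), and this allows $\delta=0.35$. ∎

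*Proof of corollary.* For (a), there are a nonzero $A\in k[T]$ and distinct irreducible polynomials $P_1,\ldots,P_h\in k[T,Y]$, monic of degree $\ge2$ in $Y$, with the following property: for each $t\in\Theta$, either $A(t)=0$ or some $P_i(t,Y)$ has a root in $k$. Put $P=Y(Y-A)P_1\cdots P_h$. This polynomial is separable in $Y$, and at each point of $\Theta$ it acquires a multiple root or its Galois group drops.

Now take $F(T,U,Y)=P(T-\psi(U),Y)$. A translation of $T$ does not change Galois groups. So $F$ has the same groups $G,G_0$ as $P$, and no point is degenerate. Every point of $\mathbf Z^n\cap(\Theta+\psi(\Gamma))$ is exceptional for $F$, and (a) follows.

For (b), take $k=\mathbf Q$ and $F=Y^2-T-a_1U_1-\cdots-a_rU_r$, and let $\Gamma$ be the group of $r$-tuples of $S$-units. Here $G=G_0$ has order $2$ and no point is degenerate, so the last assertion of the theorem applies. ∎

*Proof of the assertion in Remark 3.* By [APR, Prop. 10] there is a $c_0>0$ such that, for every large $z$, some positive integer $L\le z$ is divisible by $p-1$ for at least $\exp(c_0\log z/\log\log z)$ primes $p$. Put $\lambda=\log\log N$ and $z=\exp(\lambda^{4/3})$. For large $N$ there are then more than $3\log N$ such primes. Choose

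$$\kappa=\lfloor\log N/\log(z+1)\rfloor$$

of them, all odd and outside $S$. Their product $M$ is at most $N$.

The $S$-units, together with $0$, have at most $2L^{|S|}+1\le z^{|S|+1}$ residues modulo $M$. So the sums of at most $s$ of them have at most $z^{s(|S|+1)}\le\exp(\lambda^{-5/3}\log N)$ residues. If an integer is the sum of $y^2$ and some $S$-units, then $y$ is integral at the primes dividing $M$, and $y^2$ lies in one of at most $(2/3)^\kappa M$ classes modulo $M$. Each class has at most $2N/M$ elements in our interval. The number of integers in question is therefore at most

$$2N\,(2/3)^\kappa\exp(\lambda^{-5/3}\log N).$$

Since $\kappa\sim\lambda^{-4/3}\log N$, this is less than $N\exp(-\lambda^{-2}\log N)$ for large $N$. ∎

## References

[AHL] Zs. Ádám, L. Hajdu, and F. Luca, Representing integers as linear combinations of $S$-units, *Acta Arith.* **138** (2009), 101–107.

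[APR] L. M. Adleman, C. Pomerance, and R. S. Rumely, On distinguishing prime numbers from composite numbers, *Ann. of Math.* **117** (1983), 173–206.

[BaH] R. C. Baker and G. Harman, Shifted primes without large prime factors, *Acta Arith.* **83** (1998), 331–361.

[BeH] Cs. Bertók and L. Hajdu, A Hasse-type principle for exponential Diophantine equations and its applications, *Math. Comp.* **85** (2016), 849–860.

[Br] G. Bresciani, A higher dimensional Hilbert irreducibility theorem, *Amer. J. Math.* **147** (2025).

[C] S. D. Cohen, The distribution of Galois groups and Hilbert's irreducibility theorem, *Proc. London Math. Soc.* **43** (1981), 227–250.

[CZ] P. Corvaja and U. Zannier, Rational and integral values of rational functions at rational points (with an appendix by D. Masser), preprint, 2026, arXiv:2608.28255.

[E] P. Erdős, On the normal number of prime factors of $p-1$ and some related problems concerning Euler's $\varphi$-function, *Quart. J. Math. Oxford* **6** (1935), 205–213.

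[EGA] A. Grothendieck, Éléments de géométrie algébrique IV, troisième partie, *Publ. Math. IHÉS* **28** (1966).

[HR] H. Halberstam and H.-E. Richert, *Sieve Methods*, Academic Press, London, 1974.

[PS] A. Perucca and P. Sgobba, Kummer theory for number fields and the reductions of algebraic numbers, *Int. J. Number Theory* **15** (2019), 1617–1633.

[P] B. Poonen, *Rational Points on Varieties*, Grad. Stud. Math. **186**, Amer. Math. Soc., Providence, 2017.

[Sch1] A. Schinzel, On Hilbert's irreducibility theorem, *Ann. Polon. Math.* **16** (1965), 333–340.

[Sch2] A. Schinzel, On power residues and exponential congruences, *Acta Arith.* **27** (1975), 397–420.

[Se] J-P. Serre, *Topics in Galois Theory*, Jones and Bartlett, Boston, 1992.

[V] *Decidability of the Skolem Problem from Vojta's Conjecture*, preprint, 2026, arXiv:2612.25347.

[Z] U. Zannier, A proof of Pisot's $d^{\rm th}$ root conjecture, *Ann. of Math.* **151** (2000), 375–383.
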